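\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hp}{\hbar}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\JJ}{\mathsf{J}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Scattering diagrams from Ricci-flat metrics]{Scattering diagrams from the Ricci-flat metric\\ on Calabi-Yau hypersurfaces}
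\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_t\subset\mathbb{P}^{n+1}$ be a Calabi-Yau hypersurface degenerating to the union of the coordinate hyperplanes. We expand the K\"ahler potential of its Ricci-flat metric in Fourier series along the SYZ fibres and in $\arg t$. We prove that each Fourier coefficient is bounded, up to a subexponential factor, by the modulus of the holomorphic monomial with the same exponent. We then prove that, at a generic point of the base, there are holomorphic coordinates in which every mode that oscillates along the fibres is exponentially smaller than this bound. They are unique up to rescaling, and they are the chamber coordinates of a consistent scattering diagram. Thus Yau's metric determines all wall-crossing factors, to all orders. The results hold in every dimension, and in particular for the quintic threefold.
\end{abstract}

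\maketitle

\section{Introduction}

\subsection{Background}

Strominger, Yau and Zaslow \cite{SYZ} predicted that a Calabi-Yau manifold near a large complex structure limit is fibred by tori, and that its Ricci-flat metric is a torus invariant, or {\em semi-flat}, metric plus exponentially small instanton corrections.

The corrections to the {\em complex structure} are now well understood. Fukaya \cite{Fu} proposed to find them among the Fourier modes of a Maurer-Cartan solution, concentrated along gradient trees in the base. Kontsevich-Soibelman \cite{KS} and Gross-Siebert \cite{GS} encoded them in scattering diagrams. Chan, Leung and Ma \cite{CLM} connected the two descriptions near a joint, by obtaining consistent diagrams as semi-classical limits of formal Maurer-Cartan solutions, and they gave a global version in \cite{CLM2}. These solutions depend on auxiliary choices, and the Ricci-flat metric does not enter their construction.

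For the {\em metric}, what is known concerns mainly the semi-flat term. Gross-Wilson \cite{GW} showed that it is exponentially accurate on elliptic K3 surfaces. In higher dimensions, convergence to it on the generic region was proved by Y.~Li \cite{Li1} for the Fermat family, by Hultgren-Jonsson-Mazzon-McCleerey \cite{HJMM} for the hypersurfaces considered here, and by Li \cite{Li3}, together with work of Blum-Liu, for all polarized maximal degenerations. Local models with a large torus symmetry were studied by Zharkov \cite{Zh}. In the hyperk\"ahler case, Gaiotto-Moore-Neitzke \cite{GMN} proposed a twistor construction of the corrections from wall-crossing data; see \cite{KTZ} for K3 surfaces. There is no such construction for holonomy $SU(n)$ with $n\ge3$, and we know of no earlier result relating the Ricci-flat metric of such a manifold to a full scattering diagram.

In this paper we prove such a relation for Yau's metric on compact Calabi-Yau hypersurfaces. We keep the method of \cite{Fu,CLM}, namely Fourier expansion modulo exponentially small errors, but apply it to the solution of the complex Monge-Amp\`ere equation.

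\subsection{Main results}

Let $n\ge2$ and $N=n+2$. Let $F=\sum c_aZ^a$ be homogeneous of degree $N$ in $Z_1,\dots,Z_N$, and assume that
\begin{equation}\label{adm}
\text{the polynomials } D_l:=Z_l\,\pd F/\pd Z_l \text{ have no common zero in }\mathbb{P}^{N-1}.
\end{equation}
This holds for general $F$ and for the Fermat polynomial. After rescaling, $|F|\le1$ on the unit polydisc. We put
$$X_t=\{Z_1\cdots Z_N=tF(Z)\},\qquad |t|=e^{-1/\hp}.$$
Let $\Phi$ be a function on the cone over $X_t$ such that $\Phi(\lambda Z)=\Phi(Z)+\hp\log|\lambda|$ and $2\ii\pd\bar\pd\Phi$ is the Ricci-flat K\"ahler form.

The SYZ base is the boundary $B$ of the standard simplex in $\R^N$. The limiting metric has a Legendre transform $T:B\to B$, which is a homeomorphism. Suppose that $Tx$ is interior to the facet $B_k=\{p_k=0\}$, and choose $i$ with $x_i=0$. Then the ratios $z_l=Z_l/Z_i$, $l\ne i,k$, are coordinates on the part of $X_t$ lying near $x$. We expand the local potential in $\arg z$ and $\arg t$:
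$$\Phi-\hp\log|Z_i|=\sum_{\gamma=(m,j)}\varphi_\gamma(-\hp\log|z|)\,\frac{t^jz^m}{|t^jz^m|}.$$
Over $x$ we have $|t^jz^m|=e^{-E_\gamma(x)/\hp}$, where $E_\gamma(x)=j+\ip{m,x}$ is called the {\em area} of $\gamma$. The {\em rate} $r_x(\varphi_\gamma)$ is the supremum of all $R$ such that $|\varphi_\gamma|\le e^{-R/\hp}$ near $x$ for small $\hp$. Our first result is a bound of BPS type.

\begin{theorem}[see Theorem \ref{bps}]\label{thm1}
If $m\neq0$, then $r_x(\varphi_\gamma)\ge|E_\gamma(x)|$.
\end{theorem}

The same expansion can be made in a {\em formal chart} $\hat Z_l=Z_l(1+\cdots)$, where the dots stand for monomials of positive area. We call the chart {\em semi-flat at $x$} if the inequality in Theorem \ref{thm1} is strict for every $\gamma$ with $m\ne0$. This imposes a condition at every instanton order.

On the algebraic side, we associate to $F$, by an explicit recursion in powers of $t$, a consistent scattering diagram $\mathfrak{D}(F)$ in each facet of $B$. Each chamber carries a formal chart. Adjacent charts differ by elements of the tropical vertex group, and the charts in adjacent facets are glued by slab functions whose leading terms are restrictions of $F$. We call $x$ {\em generic} if $Tx$ lies on no rational hyperplane of its facet. Our main result is the following.

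\begin{theorem}[=Theorem \ref{main}]\label{thm2}
Let $x$ be generic. The chart of the chamber of $\mathfrak{D}(F)$ containing $Tx$ is semi-flat at $x$. Every formal chart which is semi-flat at $x$ is obtained from it by multiplying each $\hat Z_l$ by a power series in $t$. In particular, the Ricci-flat metrics determine all the wall-crossing factors of $\mathfrak{D}(F)$.
\end{theorem}

At first order in $t$ the theorem becomes a closed formula.

\begin{cor}[=Corollary \ref{first}]\label{cor1}
Let $x$ be generic, with $p=Tx\in B_k$. Let $Z^a\ne Z_1\cdots Z_N$ be a monomial of degree $N$ with $a_k=1$, and let $\gamma$ be the exponent of $tZ^a/(Z_1\cdots Z_N)$. Then
$$\lim_{\hp\to0}\ \hp^{-1}e^{E_\gamma(x)/\hp}\varphi_\gamma(x)=-\frac{c_a}{2}\,\min\{p_l\mid a_l=0\}.$$
\end{cor}

So Theorem \ref{thm1} is sharp, and the first walls are the corner loci of the limits of normalized Fourier coefficients of the metric.

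The main difficulty is Theorem \ref{thm1}. It cannot be proved locally over the smooth part of $B$, because Fourier modes are created at the singular fibres and could travel along the discriminant at a smaller cost than their area. We use no model for the metric there. Instead we construct a lift of the rotation $t\mapsto e^{\ii s}t$ whose distortion, even at the singular fibres, is at most $1+\ep$ times the semi-flat value. We then continue the Monge-Amp\`ere equation analytically in $s$ up to $|\mathrm{Im}\,s|=(1-\ep')/\hp$. Once the bound is known, the modes which attain it propagate along gradient lines, and this gives Theorem \ref{thm2}.

\begin{remark}
The diagram $\mathfrak{D}(F)$ is a structure of the kind introduced in \cite{GS}. We build it from the given family, so the local rigidity hypothesis of \cite{GS} is not needed. We do not prove that its coefficients count holomorphic discs in the mirror, and we do not determine the exact size of the modes which lie below the bound.
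\end{remark}

\subsection{A reader's guide}

Section \ref{sec:limit} states the known results that we use and sets up the Fourier expansion. Section \ref{sec:diagram} constructs $\mathfrak{D}(F)$ and is purely algebraic. Section \ref{sec:analysis} proves Theorem \ref{thm1}; its key steps are Propositions \ref{product}, \ref{xi} and \ref{complex}. Section \ref{sec:proof} proves Theorem \ref{thm2}, and from Section \ref{sec:analysis} it needs only Theorem \ref{bps}.

\section{The semi-flat limit}\label{sec:limit}

\subsection{The base and its Legendre transform}

\begin{notation}
Let $B=\{x\in\R^N\mid \min x_l=0,\ \sum x_l=1\}$, with facets $B_k=\{x_k=0\}$. For $x\in B$, let $J(x)$ be the set of indices with $x_l=0$, and $K(x)$ the set of indices at which $x_l$ is maximal. The {\em strata} are the sets $\sigma=\sigma_{J,K}=\{J(x)=J,\ K(x)=K\}$, and we write $\sigma'=\sigma_{K,J}$. The tangent space of $\sigma$ is
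$$L_\sigma=\{v\mid \textstyle\sum v_l=0,\ v=0\text{ on }J,\ v\text{ is constant on }K\}.$$
The standard inner product pairs $L_\sigma$ and $L_{\sigma'}$ perfectly. The smooth locus $B_0$ is the set where $|J(x)|=1$ or $|K(x)|=1$. For $x\in B_0$ we choose $i\in J(x)$ and $k\in K(x)$, and use $y_l-y_i$, $l\ne i,k$, as affine coordinates of a point $y\in B$ near $x$.
\end{notation}

\begin{theorem}[\cite{HJMM,AH}, and {\cite[Theorems A and B]{AHJMM}}]\label{known1}
There is a continuous $S_N$-invariant function $u$ on $B$ such that
\begin{equation}\label{ctransform}
u(y)=\max_{p\in B}\big(-\ip{p,y}-u(p)\big),
\end{equation}
with the following properties. The maximum is attained at a single point $p=Ty$. The map $T$ is a homeomorphism with $T^2=\mathrm{Id}$ and $T\sigma=\sigma'$. Near $x\in B_0$ the function $u+y_i$ is smooth in the affine coordinates, its Hessian $g$ is positive definite with constant determinant, and its partial derivatives are $p_k-p_l$.
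\end{theorem}

The cited papers consider optimal transport between the boundaries of a simplex and of its polar. In barycentric coordinates the problem is symmetric in the two sides. Uniqueness of the solution therefore gives \eqref{ctransform}, after adding a constant. We set
$$\rho(p,y)=u(p)+u(y)+\ip{p,y}\ge0.$$
This function is symmetric, and it vanishes exactly when $p=Ty$. On the $n$-dimensional strata we have $g=-\ip{dT\,\cdot\,,\cdot}$. Hence
\begin{equation}\label{duality}
|d\ip{\alpha,\cdot}|_{g(y)}=|\alpha|_{g(Ty)}\quad\text{for $\alpha$ tangent to the facet containing $Ty$.}
\end{equation}

\subsection{Convergence of the potentials}

For $Z\in X_t$ put $y_l=-\hp\log|Z_l|$. If we scale $Z$ so that $\min y_l=0$, then $\sum y_l\ge1$. Define $\pi:X_t\to B$ by $\pi_l=\min(y_l,\lambda)$, where $\lambda$ is chosen so that $\sum\pi_l=1$. The phrase ``near $x$'' will mean ``over a fixed neighborhood of $x$, for all small $t$''.

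Extend $u$ and $\rho(p,\cdot)$ to all $y$ by \eqref{ctransform}. The vector $y-\pi$ is non-negative and supported on $K(\pi)$, where $T\pi$ vanishes. Therefore
\begin{equation}\label{retract}
u(y)=u(\pi),\qquad \rho(p,y)\ge\rho(p,\pi),\ \text{ with equality if $p=0$ on $K(\pi)$.}
\end{equation}

Let $g_t$ be the Ricci-flat metric; its local potentials have Laplacian $n$. Let $\Omega$ be the residue on $X_t$ of the invariant top form of $(\C^*)^{N-1}$ multiplied by $(1-tF/\prod Z_l)^{-1}$.

\begin{theorem}\label{known2}
The following hold as $t\to0$.
\begin{enumerate}
\item With a suitable additive normalization, $\sup_{X_t}|\Phi-u(y)|\to0$ {\rm(\cite[Theorem A]{HJMM} and the hybrid convergence theorem of \cite{Li2})}.
\item $\int_{X_t}|\Omega|^2\asymp\hp^{-n}$, and the image under $\pi$ of the normalized volume converges to the Lebesgue probability measure of $B$ \cite{BJ}.
\item The diameter of $g_t$ is bounded \cite{LT}.
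\end{enumerate}
\end{theorem}

Near $x\in B_0$, the functions $z_l=Z_l/Z_i$, $l\ne i,k$, are coordinates, and up to sign
\begin{equation}\label{Omega}
\Omega=\frac{d\log z}{1-t\,(\pd F/\pd Z_k)/\prod_{l\ne k}Z_l},\qquad d\log z:=\bigwedge_l d\log z_l .
\end{equation}
The denominator differs from $1$ by a function of rate at least $x_k\ge1/N$. As in \cite{Li1}, Savin's theorem \cite{Sa} improves (1): in the coordinates $-\hp\log z_l$, the potential $\Phi+y_i$ converges to $u+y_i$ in $C^\infty$. By analytic elliptic regularity it is uniformly real analytic in these coordinates.

We use the following estimates on manifolds with $\mathrm{Ric}\ge0$, whose constants depend only on the dimension \cite{PLi,SC}.
\begin{itemize}
\item The Cheng-Yau gradient estimate.
\item The mean value inequality for non-negative subharmonic functions.
\item The weak Harnack inequality: if $v\ge0$ and $\Delta v\le c$ on a ball of radius $2r$, where $c\ge0$, then the mean of $v$ on the concentric $r$-ball is at most $C(\inf v+cr^2)$, the infimum being taken on the $r$-ball.
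\end{itemize}
By (3), the Poincar\'e constant of $X_t$ is bounded, and a ball of fixed radius contains a fixed fraction of the volume.

\subsection{Fourier modes}

\begin{notation}
Let $M=\{m\in\Z^N\mid\sum m_l=0\}$ and $M_k=M\cap\{m_k=0\}$. For $\gamma=(m,j)\in M\oplus\Z$ put
$$Z^\gamma=t^jZ^m,\qquad a_l(\gamma)=m_l+j,\qquad E_\gamma(y)=j+\ip{m,y}=\ip{a(\gamma),y}.$$
\end{notation}

\begin{definition}
Let $x\in B_0$, with $i$ and $k$ as above. A {\em formal chart} at $x$ is a tuple $\hat Z_l=Z_l\exp(\lambda_l)$, $l\ne k$. Each $\lambda_l$ is a series in monomials $Z^\gamma$, $\gamma\in M_k\oplus\Z$, with $E_\gamma(x)>0$, having finitely many terms below any given area. The {\em standard chart} is $\hat Z=Z$.

We put $w_l=\hat Z_l/\hat Z_i$, write $w^m=\hat Z^m$ and $w^\gamma=t^jw^m$, and expand
$$\varphi:=\Phi-\hp\log|\hat Z_i|=\sum_\gamma\varphi_\gamma(-\hp\log|w|)\,w^\gamma/|w^\gamma|.$$
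A mode $\gamma\ne0$ is {\em present} at $x$ if $r_x(\varphi_\gamma)\le E_\gamma(x)$, and {\em absent} otherwise. The chart is {\em semi-flat} at $x$ if all modes with $m\ne0$ are absent.
\end{definition}

Here the series are truncated at a large area $R$, which gives a holomorphic chart near $x$. Changing the truncation changes $\varphi$ by a function of rate at least $R$, so we always truncate beyond the areas under discussion. Since $\varphi_{-\gamma}=\overline{\varphi_\gamma}$, this definition of a semi-flat chart agrees with the one in the Introduction. Presence is a closed condition on $x$.

The potential is defined only up to a function of $t$. We ignore such functions, so for $m=0$ all rates refer to $d\varphi_\gamma$.

\section{Scattering diagrams}\label{sec:diagram}

\subsection{Generating functions}

Call $\gamma$ {\em effective} if $a(\gamma)\ge0$. Iterating the relation $Z_k=tF/\prod_{l\ne k}Z_l$ expands each $t^jZ^m$ with $m_k\ge0$ in the ring $R_k=\C[M_k][[t]]$. This expansion preserves effectiveness, and it is divisible by $t^{j+1}$ if $m_k>0$. By \eqref{Omega}, the exponents of $\Omega/d\log z\in R_k$ are effective.

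For $f\in\C[M][[t]]$ put
$$\oint f=\sum_{r\ge0}t^r\cdot\big(\text{constant term in $Z$ of } f\cdot(F/\textstyle\prod Z_l)^r\big),\qquad\varpi=\oint1 .$$
This is an integral over the unit torus. Taking the residue in $Z_k$ shows that
\begin{equation}\label{residue}
\oint f=\text{constant term in $z$ of }f\,\Omega/d\log z\quad\text{if $f$ has no pole along $Z_k=0$.}
\end{equation}
The point is that the left hand side does not depend on $k$.

\begin{definition}\label{gen}
Consider series
$$S(p)=\sum_lp_l\log Z_l+\vartheta(p),\qquad\vartheta(p)=\sum\vartheta_{j,m}(p)\,t^jZ^m,\qquad p\in B.$$
The sum is over effective exponents with $j\ge1$. Each $\vartheta_{j,m}:B\to\C$ is continuous, is affine on the cells of a rational subdivision, and vanishes on $B_l$ whenever $m_l<0$.

Modulo any power of $t$, the facet $B_k$ is divided into finitely many {\em chambers} on which $S$ is affine. On each of them $S(p)=\sum_{l\ne k}p_l\log\hat Z_l$ with $\hat Z_l\in Z_l(1+tR_k)$. We call $S$ a {\em generating function} if
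$$\text{(a)}\quad d\log w=\Omega/\varpi\ \text{ in every chamber},\qquad\qquad\text{(b)}\quad\oint\vartheta(p)=0 .$$
\end{definition}

Heuristically, $S(p)$ is the limit of $d^{-1}\log\theta_{dp}$ for the theta functions of \cite{GHS}. We will not use this.

\begin{prop}\label{exist}
A generating function exists. For $0\neq m\in M_k$ with all $m_l\ge-1$, its first order coefficient on $B_k$ is
$$\vartheta_{1,m}(p)=-c_{m+(1,\dots,1)}\min\{p_l\mid m_l=-1\}.$$
\end{prop}

\begin{proof}
Suppose that (a) holds modulo $t^j$. In a chamber of $B_k$ write
$$\Omega/\varpi-d\log w\equiv t^j\sum_{m\in M_k}\epsilon_mZ^m\,d\log z\pmod{t^{j+1}}.$$
Only effective exponents $(m,j)$ occur. Multiply by $w^{-m}$ and take constant terms. The constant term of a top form is invariant under formal changes of variables, so
$$t^j\epsilon_m\equiv\varpi^{-1}\oint w^{-m}-\delta_{m,0}.$$
Thus $\epsilon_0=0$.

Let $m\ne0$. Suppose that two chambers, in one facet or in two, share an $(n-1)$-cell parallel to $m$. The series $w^{-m}=Z^{-m}\exp(-\pd_m\vartheta)$ is obtained by differentiating along this cell, so it is the same for both chambers. By \eqref{residue}, they have the same $\epsilon_m$. Hence the piecewise constant function $\epsilon_m$ on $\bigcup_{m_k=0}B_k$ does not jump across cells parallel to $m$. On this union put
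\begin{equation}\label{recursion}
\vartheta_{j,m}(p)=-\int_0^{\tau(p)}\epsilon_m(p+\tau m)\,d\tau,\qquad\tau(p)=\min_{m_l<0}\frac{p_l}{|m_l|}.
\end{equation}
This function is piecewise affine. It does not jump across cells transversal to $m$, because it is Lipschitz in the direction $m$. It does not jump across cells parallel to $m$, by what we just proved. So it is continuous. It satisfies $\pd_m\vartheta_{j,m}=\epsilon_m$, and it vanishes where some $p_l$ with $m_l<0$ vanishes.

Extend it by zero to the facets $B_l$ with $m_l<0$, and then to a continuous piecewise affine function on $B$. Modulo $t^{j+1}$, adding $\vartheta_{j,m}t^jZ^m$ to $S$ changes $d\log w$ by $t^j\epsilon_mZ^m\,d\log z$ on the facets with $m_k=0$, and changes nothing on the others. Doing this for all $m$ gives (a) modulo $t^{j+1}$.

Finally, subtracting $\varpi^{-1}\oint\vartheta(p)$ achieves (b) without affecting (a). For $j=1$ we have $\epsilon_m=c_{m+(1,\dots,1)}$ by \eqref{Omega}, and \eqref{recursion} gives the stated formula.
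\end{proof}

We fix this generating function. Suppose $Tx\in B_k$. The exponents of $\log(\hat Z_l/Z_l)$ are effective and have $a_k=j\ge1$. So there are finitely many for each $j$, and
\begin{equation}\label{areabound}
E_\gamma(x)\ge jx_k\ge j/N .
\end{equation}
A generic point $x$ therefore has a formal chart, defined to all orders, which we call its {\em chamber chart}. If $Tx$ lies on exactly one rational hyperplane of $B_k$, there are two chamber charts, one on each side.

\subsection{Walls and slabs}

Let two chambers of $B_k$ meet along the hyperplane $\ip{\nu,p}=0$, where $\nu$ is integral. Continuity of $S$ gives $S^+-S^-=\ip{\nu,p}\log\ff$ for some $\ff\in1+tR_k$. Equivalently,
\begin{equation}\label{wall}
\hat Z_l^+=\hat Z_l^-\,\ff^{\,\nu_l}.
\end{equation}
The monomials $w^m$ with $\ip{\nu,m}=0$ are common to both charts. By (a), the wedge product of $d\log\ff$ with their logarithmic volume form vanishes. So $\log\ff$ is a series in $t$ and these monomials. By (b), it has no term with $m=0$.

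Hence $w^m\mapsto w^m\ff^{\ip{\nu,m}}$ is a product of commuting wall-crossing factors in the tropical vertex group \cite{GPS}. These walls form the scattering diagram $\mathfrak{D}(F)$ in $B_k$. It is consistent in the sense of \cite{CLM}, because its factors are the transition maps between charts.

The boundary between two facets, called a {\em slab}, behaves like a wall.

\begin{lemma}\label{slab}
Suppose that $Tx\in B_k\cap B_l$ lies on no other rational hyperplane. After a monomial change of coordinates, the chart on the side of $B_l$ is a formal chart at $x$ relative to $(i,k)$. This change preserves the numbers $a_r(\gamma)$, $r\ne i$, of each mode.

The two charts are related by \eqref{wall} with $\ip{\nu,p}=p_l$. The exponents of $\ff$ satisfy $a_k=a_l$ and $a_r\ge0$ for $r\ne i$. Modulo $t$, the function $\ff$ is a constant multiple of $Z_i^{-N}F|_{Z_k=Z_l=0}$.
\end{lemma}

\begin{proof}
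We have $J(x)=\{i\}$. Put $Z_i=1$. By \eqref{adm}, $F$ is a unit in the ring of power series in the $Z_r$, $r\ne i$. This ring contains every effective monomial $Z^\gamma=Z^{a(\gamma)}F^{-j}$.

Let $\hat Z$ and $\hat Z'$ be the charts on the sides of $B_k$ and $B_l$. Continuity of $S$ gives $\hat Z_r=\hat Z'_r$ for $r\ne k,l$. The power series
$$\hat Z_l\hat Z'_k\prod_{r\ne k,l}\hat Z_r\Big/\big(t\hat Z_i^N\big)$$
is a unit, congruent to $F$ modulo $(Z_k,Z_l)$. Let $\ff$ be this unit divided by its constant term. Both charts satisfy (a), so, as before, $\ff$ involves only $t$ and the common monomials. Now eliminate $\hat Z_k'$ in favor of $\hat Z_l/\ff$, which is a constant times a monomial in $t$ and $\hat Z'$.
\end{proof}

\section{Asymptotic analysis near the singular fibres}\label{sec:analysis}

\subsection{Subexponential geometry}

For $p\in B$ consider the function $\rho_p=\Phi+u(p)+\ip{p,y}$ on $X_t$. It satisfies $\Delta\rho_p\le n$, with equality where it is finite.

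\begin{lemma}\label{basic}
\begin{enumerate}
\item For each $\ep>0$ there is $r>0$ such that, for small $t$, the map $\pi$ varies by less than $\ep$ on every ball of radius $r$.
\item Let $x$ range over a compact subset of a stratum, and put $p=Tx$. Uniformly near $x$ we have $\rho_p=\rho(p,\pi)+o(1)$ and $|d\rho_p|\le C\rho(p,\pi)^{1/2}+o(1)$.
\item For such $x$, and for $y$ near $x$ in an open facet,
$$|y-x|^2_{g(y)}\le C\rho(p,y),\qquad\ip{p-Ty,\,y-x}\le C\rho(p,y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let two points of an $r$-ball lie over $x$ and $x'$. By Theorem \ref{known2} and \eqref{retract}, $\rho_{Tx}\ge\rho(Tx,\pi)-o(1)$ everywhere, and $\rho_{Tx}=o(1)$ at the first point. The same holds for $x'$. By the weak Harnack inequality, the mean of $\rho(Tx,\pi)+\rho(Tx',\pi)$ on the ball is at most $Cr^2+o(1)$. So some point of $B$ is close to both $x$ and $x'$.

(2) The first claim follows from \eqref{retract}. If $v>0$ and $\Delta v=n$ on an $r$-ball, then $v+n(r^2-\tau^2)/2$ is positive and harmonic on the product of the ball with $\{|\tau|<r\}$. So $|dv|\le C(v+r^2)/r$ at the center. Apply this to $v=\rho_p+o(1)$, with $r$ a small multiple of $\sqrt v$. By (1), $\rho_p$ is finite on this ball.

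(3) By density we may assume that $y$ lies in an $n$-dimensional stratum. Put $\alpha=\rho(p,y)$ and $\beta=\rho(x,Ty)$. Passing to the limit in (2) gives $|d\ip{p-Ty,\cdot}|_{g(y)}\le C\sqrt\alpha$. The same inequality for the pair $(p,Ty)$ in place of $(x,y)$ reads $|y-x|_{g(y)}\le C\sqrt\beta$, by \eqref{duality}. Therefore
$$\alpha+\beta=\ip{p-Ty,\,y-x}\le C^2\sqrt{\alpha\beta},$$
and $\beta\le C^4\alpha$.
\end{proof}

\begin{definition}
A family of tensors on open subsets of $X_t$ is {\em moderate} if each of its covariant derivatives is $O(e^{\ep/\hp})$ for every $\ep>0$. It is {\em negligible} if it stays moderate after multiplication by $e^{c/\hp}$ for some $c>0$.
\end{definition}

Given a point of $X_t$ over $x$, choose $i\in J(x)$, put $Z_i=1$, and write $Z_l=|t|^{x_l}\zeta_l$. Then $|\zeta_l|\le1$ at the point, and $X_t$ is given by
$$Q:=\prod_{l\ne i}\zeta_l-\frac{t}{|t|}F=0 .$$
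The differential $dQ$ is bounded away from zero. Indeed, if it were small, then $\frac t{|t|}D_l$ would be close to $\prod\zeta$ for each $l\ne i$. Since $Z_k$ is exponentially small for $k\in K(x)$, all these quantities and $F$ would be small. By Euler's identity $D_i$ would be small too, contradicting \eqref{adm}.

So $n$ of the $\zeta_l$ are coordinates on a Euclidean ball of fixed radius, on which $|\Omega|^2$ is comparable to the Euclidean volume. We call them {\em rescaled coordinates}.

\begin{lemma}\label{moderate}
At the center of the rescaled coordinates, every derivative of $g_t$, of $g_t^{-1}$ and of $\Phi+y_i$ is $O(e^{\ep/\hp})$ for every $\ep>0$, uniformly on $X_t$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1), the $\zeta_l$ are holomorphic and bounded by $e^{2\ep/\hp}$ on a $g_t$-ball of radius $r(\ep)$. So $|d\zeta_l|\le\Lambda:=C_\ep e^{2\ep/\hp}$ on the half ball. Since $\det g_t\asymp\hp^{2n}$, the metric $g_t$ is $\Lambda^C$-equivalent to the Euclidean one on a Euclidean ball of radius $\Lambda^{-C}$.

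The interior Calabi and curvature estimates depend polynomially on these constants; apply \cite{SW} to the static flow. Schauder estimates then bound every derivative by a power of $\Lambda$.
\end{proof}

Consequently, moderateness and negligibility may be tested in rescaled coordinates. The constants in the Sobolev, interpolation and elliptic estimates on $X_t$ are subexponential.

\subsection{Local circle actions}

The following construction is a version of Mikhalkin's localization \cite{Mi}. Fix $0<\delta<1/(10N)$. For $W\in\C^N\setminus0$ put
$$\bar y_l=\hp\log(\|W\|/|W_l|),\qquad W'_l=\chi(\bar y_l)W_l,$$
where $\|\cdot\|$ is the Euclidean norm, and $\chi$ is a cutoff equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty]$.

If some $\bar y_k>\delta$, then $D_k(W')=0$. By \eqref{adm}, the numbers $D_l(W')$ are then not all equal. Let $\bar D$ be their mean, and put
$$b_l=\overline{(D_l(W')-\bar D)}\Big/\sum_r|D_r(W')-\bar D|^2 ,$$
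so that $\sum b_l=0$ and $\sum b_lD_l(W')=1$. Let $\lambda$ be the small solution of $F(We^{\lambda b})=F(W')$. It is a holomorphic function of $(W',W-W',b)$ which vanishes when $W=W'$.

Thus $\lambda b$ and its logarithmic derivatives are exponentially small, and the map $Z_l=W_le^{\lambda b_l}$ is inverted by contraction. It is a diffeomorphism from $\{\prod W_l=tF(W')\}$ onto $X_t$, and $\lambda b$ is negligible. From now on we regard the $W_l$ as smooth homogeneous coordinates on
$$\XX=\bigsqcup_{|t|=e^{-1/\hp}}X_t .$$

On $\{\bar y_l>\delta\}\subset\XX$, multiplying both $W_l$ and $t$ by $e^{\ii\theta_l}$ defines a circle action, with generator $\pd_l$. These actions commute and preserve all the $\bar y_r$. We write $\pd_v=\sum v_l\pd_l$; this field is tangent to $X_t$ when $\sum v_l=0$. Tensors on $\XX$ will always be tensors along the fibres $X_t$.

\begin{lemma}\label{equiv}
Let $\eta>0$, and work where $\bar y_l>2\delta$ for all $l$ in a set $I$. Let $\tau$ be the complex structure $\JJ$, the density $|\Omega|^2$, or one of the functions $\log|Z_r/W_r|$. Then the pullback $\theta^*\tau$, $\theta\in\R^I$, extends holomorphically to the region $|\mathrm{Im}\,\theta_l|\le(1-\eta)\pi_l/\hp$, and $\theta^*\tau-\tau$ is uniformly negligible there.
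\end{lemma}

\begin{proof}
The action fixes $W'$ and $b$, and multiplies $W-W'$ by $e^{\ii\theta}$. The result is still negligible in the given region. So $\lambda^\theta=\theta^*\lambda$ extends and is negligible.

Constant factors in the coordinates do not affect $\JJ$ or $\Omega$. Hence $\theta^*\Omega$, and the span of the $(1,0)$-forms of $\theta^*\JJ$, are pulled back by $W\mapsto We^{\lambda^\theta b}$ from the hypersurface $\prod Z_l=tF(e^{\ii\theta}Z)$. In rescaled coordinates, this map and this hypersurface are holomorphic in $\theta$ and differ negligibly from their values at $\theta=0$. The conjugate objects extend by reflection.
\end{proof}

\begin{lemma}\label{short}
Let $\sum v_l=0$, and suppose that $x_l>2\delta$ whenever $v_l\ne0$. Near $x$, the function $|\pd_v|^2$ is subharmonic up to a negligible error, and $|\pd_v|\le C\hp$. The constant does not depend on $\delta$.
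\end{lemma}

\begin{proof}
Changing $\delta$ changes $V=\pd_v$ negligibly. We compute modulo negligible terms. By Lemma \ref{equiv}, $V$ is holomorphic, and $V$ and $\JJ V$ preserve the volume. The first claim follows from Bochner's formula.

For the bounded local potential $\varphi=\Phi+y_i$ we have $|V|^2=(V^2+(\JJ V)^2)\varphi$. Moreover $V\bar y_l=0$ and $(\JJ V)\bar y_l=\hp v_l$. Let $\beta$ be a cutoff near $x$ which is a fixed smooth function of the $\bar y_l$. Integration by parts gives
$$\int\beta|V|^2=\int\varphi\,(\JJ V)^2\beta\le C\hp^2\,\mathrm{vol}(X_t).$$
Now apply the mean value inequality. Here and below, a negligible error in subharmonicity is removed by adding an exponentially small multiple of $\varphi$.
\end{proof}

Let $f=\Phi-\hp\log\|W\|$, a function on $\XX$.

\begin{lemma}\label{symmetry}
After adding to $\Phi$ a function of $t$ which tends to $0$, there is a function $f_0$ such that $f-f_0$ is negligible and $\pd_lf_0=0$ on $\{\bar y_l>4\delta\}$ for every $l$.
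\end{lemma}

\begin{proof}
Differentiate the Monge-Amp\`ere equation along $\pd_l$. By Lemma \ref{equiv}, $\Delta(\pd_lf)$ is a negligible function plus a constant on each $X_t$, and the constant does not depend on $l$.

Let $x_l,x_r>2\delta$ and put $\psi=(\pd_l-\pd_r)f$. Near $x$, the function $\psi$ is moderate and $|\Delta\psi|\le e^{-c/\hp}$. It has mean zero on circle orbits of length at most $C\hp$. Let $\mu(s)$ be the supremum of $|\psi|$ on the ball of radius $s$ about a given point. For a large constant $L$, the gradient estimate on balls of radius $L\hp$ gives
$$\mu(s-2L\hp)\le\tfrac12\mu(s)+e^{-c/\hp}.$$
Iterating from a fixed radius shows that $\psi$ is exponentially small. By interpolation it is negligible.

Let $\beta_l=\beta(\bar y_l)$, where $\beta$ rises from $0$ to $1$ on $[3\delta,4\delta]$. The function $h=\sum\beta_l\pd_lf/\sum\beta_l$ is globally defined, and it differs negligibly from $\pd_lf$ on $\{\bar y_l\ge3\delta\}$. So $\Delta h$ is a constant plus a negligible function. Integrating, we see that the constant is negligible. Hence $h$ is a function of $\arg t$ plus a negligible function.

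This function of $\arg t$ has negligible mean, because $\pd_lf$ has mean zero on its orbits. We can therefore remove it by renormalizing $\Phi$. By Theorem \ref{known2}(1), the renormalization has oscillation $o(1)$. Now $\pd_lf$ is negligible on $\{\bar y_l\ge3\delta\}$. As in \cite{CG}, put $f_0=\prod_l(1-\beta_l+\beta_l\mathrm{Av}_l)f$, where $\mathrm{Av}_l$ averages over the $l$-th circle.
\end{proof}

\subsection{The metric along a stratum}

Fix $x\in\sigma$ and $p=Tx$. Take $\delta$ so small that $x_l>2\delta$ for all $l\notin J(x)$.

\begin{lemma}\label{limsup}
Let $q_t$ be either $\hp^{-2}|\pd_v|^2$ with $v$ as in Lemma \ref{short}, or $|d\ip{\alpha,y}|^2$ with $\alpha\in L_{\sigma'}$. Let $q$ be its limit over the open facets, and put $q^*=\limsup_{y\to x}q(y)$.
\begin{enumerate}
\item For every $\ep>0$ we have $q_t\le q^*+\ep$ near $x$.
\item Let $i\in J(x)$ and $\Sigma_\ell=\{y\in B_i\mid\rho(p,y)<\ell\}$. If $q=|v|_g^2$ with $v\in L_\sigma$, then the mean of $|q-q^*|$ on $\Sigma_\ell$ tends to $0$ as $\ell\to0$.
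\end{enumerate}
\end{lemma}

\begin{proof}
The function $\ip{\alpha,y}$ is bounded and pluriharmonic near $x$. So in both cases $q_t$ is bounded, and subharmonic up to a negligible error.

(1) Near $x$, the function $(q_t-q^*-\ep/2)_+$ tends to $0$ in measure, by smooth convergence over the open facets and Theorem \ref{known2}(2). The mean value inequality makes the convergence uniform.

(2) Permutations of $J(x)$ preserve $q$ and $\rho(p,\cdot)$, and act transitively on the facets containing $x$. So there are points $y'$ in the interior of $B_i$, arbitrarily close to $x$, with $q(y')>q^*-\ep$.

For $y$ in the interior of $\Sigma_\ell$, the Cauchy-Schwarz inequality bounds the squared $g$-length of the segment $[y',y]$ by $\ip{Ty'-Ty,\,y-y'}$. By Lemma \ref{basic}(3), this is at most $C\ell$ if $y'$ is close enough to $x$. Hence a ball of radius $C\sqrt\ell$ centered over $y'$ contains, for small $t$, the preimage of any given compact subset of the interior of $\Sigma_\ell$.

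By Lemma \ref{basic}(2), the doubled ball lies over $\{\rho(p,\cdot)\le C'\ell\}$. By convexity and symmetry, the measure of this set is at most $C''|\Sigma_\ell|$. For small $\ell$, part (1) lets us apply the weak Harnack inequality to $q^*+\ep-q_t$ on the ball. Letting $t\to0$, we find that the non-negative function $q^*+\ep-q$ has mean at most $C\ep$ on $\Sigma_\ell$.
\end{proof}

Let $P_\sigma(y)$ be the point in the affine span of $\sigma$ determined by $\ip{\alpha,P_\sigma y}=\ip{\alpha,y}$ for all $\alpha\in L_{\sigma'}$. Near $\sigma$ we also write $P_\sigma$ for the function $P_\sigma(\bar y)$ on $\XX$. For a map $\xi$ to $\{\sum\xi_l=1\}\subset\R^N$, such that $\pd_l$ is defined on the support of $\xi_l$, put
$$A_\xi=\sum_ld\xi_l\otimes\pd_l\in\mathrm{End}(TX_t).$$
For a semi-flat metric and $\xi=y$, its operator norm is exactly $\hp$.

\begin{prop}\label{product}
For every $\ep>0$ we have $\|A_{P_\sigma}\|\le(1+\ep)\hp$ near $x$.
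\end{prop}

\begin{proof}
For $v\in L_\sigma$ let $G(v)=\limsup_{y\to x}|v|^2_{g(y)}$. By Lemma \ref{limsup}(2), $G$ is a limit of averages of quadratic forms, so it is a quadratic form. Put $r=\rho(p,\cdot)$. This is a non-negative convex function on $B_i$ which vanishes at $x$. We claim that
\begin{equation}\label{secondorder}
r(x+sv)=\tfrac12G(v)s^2+o(s^2).
\end{equation}
The upper bound follows by approximating the line $x+\R v$ by parallel lines in the open facet.

For the lower bound, fix $\eta\in(0,1)$ and put $s'=(1-\eta)s$. For $y\in x+\eta(\Sigma_{s^2}-x)$ and $|\tau|\le s'$, convexity gives
\begin{equation}\label{convex}
r(y+\tau v)\le\eta s^2+(1-\eta)\,r\big(x+\tfrac{\tau}{1-\eta}v\big)\le Cs^2 .
\end{equation}
These points $y$ fill a fixed fraction of $\Sigma_{Cs^2}$. By Lemma \ref{limsup}(2) and Fubini's theorem, we can choose $y$ so that $|v|_g^2>G(v)-\eta$ at $y+\tau v$ for all $\tau$ outside a set of measure $o(s)$. Then
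$$r(y+s'v)+r(y-s'v)\ge(G(v)-\eta-o(1))\,s'^2 .$$
Use \eqref{convex} and let $\eta\to0$. We get $r(x+sv)+r(x-sv)\ge G(v)s^2-o(s^2)$. Together with the upper bound, this proves \eqref{secondorder}. By convexity, \eqref{secondorder} is locally uniform in $v$.

The same argument at $p\in\sigma'$ gives a quadratic form $H$ on $L_{\sigma'}$. By \eqref{duality}, $H(\alpha)=\limsup_{y\to x}|d\ip{\alpha,\cdot}|_g^2$. For small $\alpha\in L_{\sigma'}$ and $v\in L_\sigma$,
\begin{align*}
0\le\rho(p+\alpha,x+v)&=\rho(p+\alpha,x)+\rho(p,x+v)+\ip{\alpha,v}\\
&=\tfrac12H(\alpha)+\tfrac12G(v)+\ip{\alpha,v}+o(|\alpha|^2+|v|^2).
\end{align*}
So the quadratic form on the right is non-negative, which forces $G>0$. Equality holds for $x+v=T(p+\alpha)$, and then $|v|=O(|\alpha|)$. Hence for each $\alpha$ the minimum of this form over $v$ is $0$. That is, $H$ is the dual form of $G$.

Choose a $G$-orthonormal basis $v_r$ of $L_\sigma$, with dual basis $\alpha_r$. Up to a negligible term, $A_{P_\sigma}=\sum_r d\ip{\alpha_r,y}\otimes\pd_{v_r}$. By Lemma \ref{limsup}(1), the Gram matrices of the $d\ip{\alpha_r,y}$ and of the $\hp^{-1}\pd_{v_r}$ are both at most $1+\ep/2$ near $x$. This gives the bound.
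\end{proof}

\subsection{The monodromy flow in complex time}

\begin{definition}
A bounded moderate map $\xi:\XX\to\{\sum\xi_l=1\}$ is {\em admissible} if, for every $l$, the component $\xi_l$ is supported in $\{\bar y_l>5\delta\}$ and $\pd_l\xi=0$ on $\{\bar y_l>4\delta\}$.
\end{definition}

\begin{prop}\label{xi}
Let $\ep>0$. For all sufficiently small $\delta$ there is an admissible $\xi$ such that, for small $\hp$,
$$\|A_\xi\|\le(1+\ep)\hp,\qquad|\xi_l-\pi_l|\le\ep,\qquad|\xi_l|\le(1+\ep)\pi_l .$$
\end{prop}

\begin{proof}
We glue the maps $P_\sigma$ by logarithmic cutoffs. Near a compact part of $\sigma$, the continuous function $r_\sigma(y)=\rho(TP_\sigma y,y)$ on $B$ vanishes exactly on $\sigma$. Fix $p_0\in\sigma'$ and consider on $\XX$ the function
$$\tilde r_\sigma=f_0+\ip{p_0,\bar y-P_\sigma}-u(P_\sigma).$$
The restriction $u|_\sigma$ is $C^1$, with differential $-\ip{T\,\cdot\,,\cdot}$. So at each point, the value and the differential of $\tilde r_\sigma$ agree, up to negligible terms, with those of $\rho_p$ for $p=TP_\sigma$. By Lemma \ref{basic}(2),
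\begin{equation}\label{cut1}
\tilde r_\sigma=r_\sigma\circ\pi+o(1),\qquad|d\tilde r_\sigma|\le C\sqrt{r_\sigma}+o(1).
\end{equation}

Next let $x$ lie near this compact part, in a higher stratum $\tau$. By Lemma \ref{basic}(3),
$$\limsup_{y\to x}|x-P_\sigma x|_{g(y)}\le\limsup_{y\to x}\big(|y-P_\sigma x|_{g(y)}+|y-x|_{g(y)}\big)\le C\sqrt{r_\sigma(x)}.$$
Since $P_\tau x=x$, Lemmas \ref{short} and \ref{limsup}(1) give
\begin{equation}\label{cut2}
|\pd_{P_\sigma-P_\tau}|\le 2C\hp\sqrt{r_\sigma}\quad\text{near }x .
\end{equation}
The constants in \eqref{cut1} and \eqref{cut2} depend only on the compact part of $\sigma$.

List the strata $\sigma_1,\sigma_2,\dots$ by non-decreasing dimension, and write $P_\nu$ and $r_\nu$ for the objects attached to $\sigma_\nu$. We choose cutoffs $\chi_\nu$ inductively. The support $C_\nu$ of $\prod_{\mu<\nu}(1-\chi_\mu)$ misses the earlier strata, so $C_\nu\cap\sigma_\nu$ is compact. Choose a neighborhood $O_\nu$ of it so small that:
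\begin{itemize}
\item its closure meets only $\sigma_\nu$ and strata having $\sigma_\nu$ in their closure;
\item on $O_\nu$, the map $P_\nu$ satisfies the three required inequalities with $\ep/2$;
\item \eqref{cut2} holds with $(\sigma,\tau)=(\sigma_\mu,\sigma_\nu)$ wherever $O_\nu$ meets the transition region of an earlier cutoff $\chi_\mu$.
\end{itemize}
On $O_\nu$, let $\chi_\nu$ be a smooth function of $\log r_\nu$ which equals $1$ below $-2L_\nu$, equals $0$ above $-L_\nu$, and has slope at most $2/L_\nu$. For large $L_\nu$ it extends by zero over $C_\nu$.

Transfer these cutoffs to $\XX$ by replacing $r_\nu$ with $\tilde r_\nu$. In doing so we replace $u|_{\sigma_\nu}$ by a smooth function which is $C^1$-close to it compared with $e^{-2L_\nu}$. Put
$$\xi=\sum_\nu\chi_\nu\prod_{\mu<\nu}(1-\chi_\mu)\,P_\nu .$$
Then $A_\xi$ is a convex combination of the $A_{P_\nu}$ plus
$$\sum_\nu\prod_{\mu<\nu}(1-\chi_\mu)\ d\chi_\nu\otimes\pd_{P_\nu-\bar P_\nu},$$
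where $\bar P_\nu$ is a convex combination of later maps $P_\mu$. By \eqref{cut1} and \eqref{cut2}, the $\nu$-th term has norm at most $C\hp/L_\nu$. The constant is known before $L_\nu$ is chosen, so the sum can be made smaller than $\ep\hp/2$.

None of these choices depends on $\delta$. The map $\xi$ is built from $f_0$ and the $\bar y_l$, and $\pi_l$ is bounded below on the support of $\xi_l$. So $\xi$ is admissible for small $\delta$.
\end{proof}

For admissible $\xi$, the flow $\Fl_s$ of $\pd_\xi$ moves a point $z$ by the torus element $s\,\xi(z)$, and it maps $X_t$ to $X_{e^{\ii s}t}$. Let $h$ be $f-f_0$ minus its mean on each $X_t$. The next step is a nonlinear form of the Combes-Thomas argument \cite{CT}.

\begin{prop}\label{complex}
Let $\xi$ be admissible. Suppose that $\kappa\|A_\xi\|\le(1-\eta)\hp$ and $\kappa|\xi_l|\le(1-\eta)\pi_l$, where $\kappa,\eta>0$. Then, for small $\hp$, the function $s\mapsto\Fl_s^*h$ extends holomorphically to the rectangle $|\mathrm{Re}\,s|<1$, $|\mathrm{Im}\,s|<\kappa/\hp$, and it is bounded by $1$ there.
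\end{prop}

\begin{proof}
Write $A=A_\xi$. Admissibility gives $A^2=0$. For every tensor $\tau$ and real $s$,
$$\Fl_s^*\tau=(1+sA)^*\big(\theta^*\tau\big)\big|_{\theta=s\xi}.$$
Let $\omega_0$ be the K\"ahler form defined by $f_0$. Its local potential $f_0+\bar y_i-\hp\log|Z_i/W_i|$ is invariant except for the last term.

By Lemma \ref{equiv}, the pullbacks $\JJ_s$, $\omega_s$ and $\mu_s$ of $\JJ$, $\omega_0$ and $|\Omega|^2$ extend holomorphically to the rectangle. Each has the form $(1+sA)^*(\tau+\text{negligible})$. Fix $t$, and multiply $\mu_s$ by the constant for which $\int\mu_0=\int\omega_0^n$. Then $\omega_s^n/\mu_s-1$ is negligible. Consider the equation
\begin{equation}\label{cma}
(\omega_s+dd^c_s\psi)^n=e^c\mu_s,\qquad\int_{X_t}\psi\,\mu_s=0,
\end{equation}
for a complex function $\psi$ and a constant $c$, where $d^c_s\psi=-d\psi\circ\JJ_s$.

Since $\omega_s$ is closed, the linearization at $0$ is of divergence form. Up to a negligible change of coefficients, its Dirichlet form is
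$$\int g_t\big((1-sA)^{\top}d\psi,\ (1-sA)^{\top}d\bar\psi\big),$$
where $g_t$ is extended bilinearly. For imaginary $s$ the cross terms are imaginary, so the real part of the integrand is
$$|d\psi|^2-|s|^2|A^{\top}d\psi|^2\ge\eta\,|d\psi|^2 .$$
The real part of $s$ changes this by $O(\hp)|d\psi|^2$. The Poincar\'e inequality and the Lax-Milgram lemma now invert the linearized equation for $(\psi,c)$. The operator is strongly elliptic with moderate coefficients, so the inverse has subexponential norm in any fixed Sobolev space.

The nonlinear terms also have subexponential bounds, while the initial error is exponentially small. The contraction principle gives an exponentially small solution of \eqref{cma}. It is holomorphic in $s$, and it is the only exponentially small solution. For real $s$, the function $\Fl_s^*h$ is such a solution, by Lemma \ref{symmetry}.
\end{proof}

\begin{theorem}\label{bps}
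There is a constant $0<c_0<1/(2N)$ such that the following hold in every formal chart at every $x\in B_0$.
\begin{enumerate}
\item For $\gamma\ne0$ we have $r_x(\varphi_\gamma)\ge|E_\gamma(x)|$ and $r_x(\varphi_\gamma)>0$.
\item For each $R$, the function $\varphi$ is near $x$ a finite sum of Fourier modes up to $O(e^{-R/\hp})$.
\item In the standard chart and in the chamber charts, $r_x(\varphi_\gamma)\ge c_0|a_l(\gamma)|$ whenever $x_l\ge1/(2N)$.
\end{enumerate}
Differentiation does not decrease any of these rates.
\end{theorem}

\begin{proof}
Let $I$ be the complement of $J(x)$, and take $\delta$ so small that $x_l>5\delta$ on $I$. The torus $(S^1)^I$ acts near $x$ and preserves $f_0$. Let $h_a$, $a\in\Z^I$, be the Fourier components of $h$. They satisfy $\Fl_s^*h_a=e^{\ii s\ip{a,\xi}}h_a$. So in the situation of Proposition \ref{complex},
\begin{equation}\label{decay}
|h_a|\le e^{-\kappa|\ip{a,\xi}|/\hp}.
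\end{equation}

We apply this twice. First fix $0<\nu\le1/(2N)$ and an index $l$ with $x_l\ge\nu$. Let $\beta_r=\beta(\bar y_r)$, where $\beta$ rises from $0$ to $1$ on $[\nu/3,2\nu/3]$. With $e_r$ the standard basis of $\R^N$, take
$$\xi=\beta_le_l+(1-\beta_l)\sum_r\beta_re_r\Big/\sum_r\beta_r .$$
This is admissible for small $\delta$, and it equals $e_l$ near $x$. Where $d\beta_r\ne0$, the form $d\bar y_r$ is, up to a negligible term, a convex combination of forms $d(y_r-y_{r'})$ with $\bar y_{r'}<\nu$. These are bounded, by Lemma \ref{basic}(1) and the gradient estimate. So Lemma \ref{short} gives $\|A_\xi\|\le C(\nu)\hp$. Hence
\begin{equation}\label{gap}
|h_a|\le e^{-c(\nu)|a_l|/\hp}\quad\text{near }x,
\end{equation}
where $0<c(\nu)<\nu$ is independent of $x$ and $\delta$. We put $c_0=c(1/(2N))$.

Second, take $\xi$ from Proposition \ref{xi}, with $\kappa=1-2\ep$. Near $x$ we have $|\ip{a,\xi-x}|\le2\ep\sum|a_l|$, and \eqref{gap} bounds $\sum|a_l|$ by a fixed multiple of $r_x(h_a)$. So \eqref{decay} gives
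\begin{equation}\label{sharp}
r_x(h_a)\ge(1-C_x\ep)\,|\ip{a,x}| .
\end{equation}

It remains to pass to holomorphic charts. Let a torus act by translation of the angular coordinates, and let $\mathsf{R}$ be a seminorm on its character lattice. Call a moderate function {\em controlled} if it satisfies (2) for this torus and its $a$-th component has rate at least $\mathsf{R}(a)$. Controlled functions form an algebra. By interpolation, differentiation does not decrease the rate of a moderate function, so this algebra is stable under differentiation.

Consider a change of coordinates which preserves $t$ and differs from the identity by negligible controlled functions. Taylor's formula, taken to a large finite order, shows that it preserves controlled functions and that its inverse has the same form.

The change from the $W_l/W_i$ to the $z_l$ is of this kind for the seminorms in \eqref{gap} and \eqref{sharp}. Indeed, near $x$ the function $\lambda b$ is a power series in the $W_l/W_i$, $l\in I$, with invariant moderate coefficients. The restriction of a character $\gamma$ to $(S^1)^I$ is $(a_l(\gamma))_{l\in I}$, and its pairing with $x$ is $E_\gamma(x)$. Letting $\ep\to0$, we obtain (3) and the first part of (1) in the standard chart.

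Uniform real analyticity bounds the $m$-th Fourier coefficient in $\arg z$ by $Ce^{-c|m|/\hp}$. The estimate \eqref{gap} controls $j=a_k$. Together they give (2) and the positivity of the rates.

Finally, passing to a formal chart is a controlled change for the full torus and the seminorm $|E_\gamma(x)|$. For a chamber chart it is also controlled for the seminorms in (3), because its exponents have $a_r\ge0$ for all $r\in I$.
\end{proof}

\section{Ricci-flat metrics and scattering diagrams}\label{sec:proof}

By Theorem \ref{bps}, a present mode has positive area, and its rate equals its area. Locally in $x$, only finitely many present modes have area below a given bound. In the standard chart and in the chamber charts, a present mode satisfies
\begin{equation}\label{support}
|a_l(\gamma)|\le E_\gamma(x)/c_0\quad\text{whenever }x_l\ge1/(2N).
\end{equation}
Areas are additive. So a product of derivatives of Fourier coefficients has rate larger than its total area as soon as one of its modes is absent.

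\subsection{Propagation along gradient lines}

If $Ty\in B_k$, the descending gradient flow of $E_\gamma$ moves $p=Ty$ along the straight line $p+\tau m$.

\begin{lemma}\label{propagate}
Let $\gamma=(m,j)$, with $m\ne0$, be present at $x$ in a formal chart. Suppose that $\gamma$ is not a sum of two or more modes present at $x$, and that the $\gamma$-th coefficient of $\log|\Omega/d\log w|$ has rate larger than $E_\gamma(x)$. Then $\gamma$ is present along an initial segment of the descending gradient line of $E_\gamma$ from $x$.
\end{lemma}

\begin{proof}
Write $-\hp\log w=y-\ii\hp\theta$. Up to a function of $t$, the Monge-Amp\`ere equation is
$$\log\det\Big(\big(\pd_{y_l}+\tfrac{\ii}{\hp}\pd_{\theta_l}\big)\big(\pd_{y_r}-\tfrac{\ii}{\hp}\pd_{\theta_r}\big)\varphi\Big)=\log|\Omega/d\log w|^2 .$$
Expand it about the Hessian $g_\hp$ of the zero mode $\varphi_0$, which converges smoothly to $g$. Write $\varphi_\gamma=\psi\,e^{-E_\gamma/\hp}$. By Theorem \ref{bps}, applied at all points near $x$, the function $\psi$ is subexponential. By hypothesis, the $\gamma$-th coefficient of the nonlinear terms has rate larger than $E_\gamma(x)$. Hence, near $x$,
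$$\mathcal{L}\psi:=g_\hp^{lr}\big(\hp\,\pd_{y_l}-2m_l\big)\pd_{y_r}\psi=O(e^{-c/\hp}).$$

Choose coordinates $(\tau,\zeta)$ centered at $x$ in which $\pd_\tau=-\nabla E_\gamma$. Suppose that $\gamma$ is absent at a point $(\tau',0)$ of this neighborhood, with $\tau'>0$. Put
$$b=\tau+\nu-L|\zeta|^2,\qquad D=\{b>-\nu,\ \tau<\tau'\}.$$
Take $\nu>0$ small, and $L$ so large that $\psi$ is exponentially small on the end $\{\tau=\tau'\}$ of $D$. For small $\eta>0$,
$$\mathcal{L}e^{-\eta b/\hp}=\hp^{-1}\big(\eta^2|db|^2-2\eta+o(1)\big)e^{-\eta b/\hp}\le-|\mathcal{L}\psi|\quad\text{on }D,$$
and $|\psi|\le e^{-\eta b/\hp}$ on $\pd D$. The maximum principle, applied to the real and imaginary parts, gives $|\psi|\le2e^{-\eta b/\hp}$ on $D$. Since $b(x)>0$, the mode $\gamma$ is absent at $x$, a contradiction.
\end{proof}

\begin{lemma}\label{light}
If $Tx$ is interior to $B_k$, then every mode present at $x$, in the standard chart or in a chamber chart, has area at least $c_0$.
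\end{lemma}

\begin{proof}
By \eqref{areabound} it suffices to treat the standard chart. Since $(Tx)_l=0$ implies $x_l\ge1/N$, there is $\delta_1>0$ such that $(Tx)_l\le\delta_1$ implies $x_l\ge1/(2N)$.

Suppose that the lemma fails. It then fails somewhere on a compact set $C=\{p\in B_k\mid p_l\ge\delta_2\text{ for }l\ne k\}$ with $0<\delta_2<\delta_1$. Choose a present pair $(x,\gamma)$ with $Tx\in C$ and of least area. This area is less than $c_0$. By \eqref{support}, $j=a_k=0$, and $m_l=0$ whenever $(Tx)_l\le\delta_1$. So $m\ne0$, and the line $Tx+\tau m$ stays in $C$ for small $\tau>0$.

Lemma \ref{propagate} applies, by minimality and \eqref{Omega}. It produces present pairs over $C$ of smaller area, a contradiction.
\end{proof}

\subsection{The chamber charts are semi-flat}

We first record the effect of a change of chart $\hat Z'_l=\hat Z_l\exp(\lambda_l)$. The new potential is
\begin{equation}\label{change}
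\varphi'(y,\theta)=\varphi\big(y_l+\hp\,\mathrm{Re}(\lambda_l-\lambda_i),\ \theta_l-\mathrm{Im}(\lambda_l-\lambda_i)\big)-\hp\,\mathrm{Re}\,\lambda_i ,
\end{equation}
where the $\lambda_l$ are expanded in the new monomials. Apply Taylor's formula. Modulo terms of rate larger than $E_\gamma(x)$, the difference $\varphi'_\gamma-\varphi_\gamma$ is a sum over decompositions
\begin{equation}\label{decomp}
\gamma=\gamma'+\alpha_1+\dots+\alpha_r,\qquad r\ge1,
\end{equation}
in which $\gamma'$ is zero or present in the old chart, and the $\alpha$'s are exponents of the $\lambda_l$. Conjugate monomials do not contribute, because their rate is larger than their area.

If $Tx$ is interior to $B_k$, and $\lambda_{l,\gamma}$ denotes the $\gamma$-th coefficient of $\lambda_l$, then the term with $\gamma'=0$ and $r=1$ is
\begin{equation}\label{linear}
-\frac\hp2\Big(\sum_{l\ne k}(Ty)_l\,\lambda_{l,\gamma}+o(1)\Big)e^{-E_\gamma(y)/\hp}.
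\end{equation}

\begin{theorem}\label{main}
Let $x$ be generic. The chamber chart is semi-flat at $x$. Every formal chart which is semi-flat at $x$ differs from it by multiplying each $\hat Z_l$ by an element of $1+t\C[[t]]$.
\end{theorem}

\begin{proof}
Call a pair $(p,\gamma)$, with $p\in B_k$ and $\gamma=(m,j)\in M_k\oplus\Z$, {\em transversal} if $m\ne0$ and $p$ lies on no rational hyperplane of $B_k$ parallel to $m$. This property is preserved along the line $p+\tau m$.

It implies that $p$ lies on at most one rational hyperplane, since the pencil spanned by two of them contains one parallel to $m$. In particular $Tp\in B_0$, and there are one or two chamber charts at $p$. If a transversal mode is a sum of modes, then one of the summands is transversal.

We prove that no transversal pair is present, at $Tp$, in any chamber chart at $p$. This contains the first assertion.

Define the {\em order} of a pair to be $a_k(\gamma)$ if $p$ is interior to $B_k$, and $\min(a_k(\gamma),a_l(\gamma))$ if $p\in B_k\cap B_l$. In the second case transversality means $a_k\ne a_l$. By Lemma \ref{slab} we may then label the facets so that $a_k<a_l$, and the line $p+\tau m$ enters the interior of $B_k$. The {\em complexity} of the pair is
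$$\big(\lfloor E_\gamma(Tp)/c_0\rfloor,\ \text{order}\big),$$
ordered lexicographically. For present pairs, \eqref{support} bounds the second entry from below in terms of the first.

Suppose that present transversal pairs exist, and take one, $(p,\gamma)$, of least complexity. If $p$ lies on a slab, take $\gamma$ of least area among such modes at $p$. We claim that:
\begin{quote}
$(*)$ $\gamma$ is not the sum of a present transversal mode $\gamma'$ and one or more further terms, each of which is a present mode or a nonzero exponent of the wall or slab function at $p$.
\end{quote}
Indeed, if one of the further terms has area at least $c_0$, then $\gamma'$ has smaller complexity. Otherwise $p$ lies on a slab, by Lemma \ref{light} and \eqref{areabound}. All the further terms then have $a_k=a_l=0$, by \eqref{support} and Lemma \ref{slab}. So $\gamma'$ has the same order as $\gamma$ and smaller area. Both cases contradict the choice of $\gamma$.

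The exponents of a wall or slab function are parallel to its hyperplane. So $(*)$ and \eqref{decomp} show that $\gamma$ is present in both charts at $p$, if there are two. By $(*)$, it is not a sum of two or more present modes. By Definition \ref{gen}(a), $\Omega/d\log w$ depends only on $t$. Lemma \ref{propagate} now shows that $\gamma$ is present at $p+\tau m$ for all small $\tau>0$. Here we use that, to any finite order, the charts at these points agree with one of the charts at $p$.

The area decreases along the line and the order is unchanged, so these pairs again have least complexity. They are interior to $B_k$, and at interior points the argument above applies to every present transversal pair of least complexity. Presence is also a closed condition. So $\gamma$ is present along the whole line, up to and including the point where the line leaves $B_k$.

This point lies on a slab $B_k\cap B_{l'}$ with $m_{l'}<0$. The order there is $a_{l'}=a_k+m_{l'}<a_k$. The complexity has dropped, which is a contradiction.

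For uniqueness, compare two semi-flat charts at $x$. By \eqref{decomp}, rescaling by power series in $t$ preserves semi-flatness. So we may assume that the $\lambda_l$ have no terms with $m=0$. If they do not all vanish, let $\gamma$ be one of their exponents of least area. The only decomposition \eqref{decomp} of $\gamma$ has $\gamma'=0$ and $r=1$. The function $\sum_l p_l\lambda_{l,\gamma}$ does not vanish on any open subset of $B_k$. So \eqref{linear} has rate exactly $E_\gamma(x)$, and $\gamma$ is present in one of the two charts. This is a contradiction.
\end{proof}

The remaining rescaling is fixed by Definition \ref{gen}(b), which says that $\oint\log(\hat Z_l/Z_l)=0$. So the Ricci-flat metrics single out the chamber charts, and by \eqref{wall} they determine every wall function.

\begin{cor}\label{first}
Let $x$ be generic, with $p=Tx\in B_k$. Let $\gamma=(m,1)$ be effective, with $0\ne m\in M_k$. In the standard chart,
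$$\lim_{\hp\to0}\ \hp^{-1}e^{E_\gamma(x)/\hp}\varphi_\gamma(x)=-\frac{c_{a(\gamma)}}{2}\,\min\{p_l\mid a_l(\gamma)=0\}.$$
\end{cor}

\begin{proof}
Apply \eqref{change} to pass from the chamber chart to the standard chart. The mode $\gamma$ is absent in the chamber chart. By Theorem \ref{main}, the modes present in that chart have the form $(0,j)$, and positivity of the area gives $j\ge1$. The exponents of the change of chart also have $j\ge1$.

Since $\gamma$ has $j=1$, only the term \eqref{linear} contributes. In it, $\sum_l p_l\lambda_{l,\gamma}=-\vartheta_{1,m}(p)$. So the limit is $\frac12\vartheta_{1,m}(p)$, and Proposition \ref{exist} gives its value.
\end{proof}

\end{document}
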